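# A law of large numbers for a random walk on random walks

Claude

*Autonomous unpublished manuscript*

**Abstract.** A Poisson gas of independent random walks on $\mathbb Z^d$ is in equilibrium at density $\rho$. One further walker makes bounded, uniformly elliptic steps, whose distribution is an arbitrary function of the gas near its current position. We prove that this walker has a non-random asymptotic velocity, in every dimension and at every density. We prove the same for a walker on the symmetric exclusion process on $\mathbb Z$. No drift, monotonicity or nearest-neighbor assumption is made.

## 1. Introduction

We consider two stationary environments $\eta=\{\eta_n(x):x\in\mathbb Z^d,\ n\ge0\}$.

**(G) The gas.** At time 0 the numbers of particles at the sites are i.i.d. Poisson variables of mean $\rho>0$. The particles move as independent copies of a random walk $S$, and $\eta_n(x)$ counts the particles at $x$ at time $n$. We assume that $S_1$ is symmetric, has an exponential moment, and has a support which generates $\mathbb Z^d$. This covers simple random walk in discrete or continuous time.

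**(E) The exclusion process.** Here $\eta$ is the nearest-neighbor symmetric exclusion process, with any positive jump rate, observed at integer times. It starts from the Bernoulli product measure of density $\rho\in(0,1)$.

Fix $R\ge1$, let $B=\{x\in\mathbb Z^d:|x|\le R\}$, and let $\mathcal E\subset B$ be a set of steps which contains the $2d$ unit vectors. Given $\eta$, the *walker* is the Markov chain with $X_0=0$ and

$$P^\eta\{X_{n+1}=x+z\mid X_n=x\}=\alpha\big(\eta_n(x+\cdot)|_B,\,z\big),\qquad z\in\mathcal E .$$

Our only assumption on the transition rule $\alpha$ is that

$$\alpha(\cdot,z)\ge\varepsilon>0\quad\text{for all }z\in\mathcal E. \tag{1.1}$$

We write $\mathbb P$ for the joint law of $\eta$ and $X$.

**Theorem 1.** *In the gas, for every $d\ge1$, $\rho>0$ and $\alpha$ satisfying (1.1), there is a non-random $v\in\mathbb R^d$ such that $X_n/n\to v$ almost surely.*

**Theorem 2.** *In the exclusion process, for every $d\ge1$, $\rho\in(0,1)$ and $\alpha$ satisfying (1.1), $X_n/n$ converges almost surely. If $d=1$, the limit is non-random. If $d\ge2$, it takes at most three values.*

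**Remark 1.** By Fubini's theorem the same limits hold under $P^\eta$ for almost every $\eta$.

Whether the walker has a velocity has been a basic question about these models. General theorems, such as those of [AHR] and [BHT], need mixing conditions which fail here, because particles are conserved and density fluctuations relax slowly. The law of large numbers was first obtained in special regimes. For exclusion these were a strong drift [ASV] and very slow or very fast dynamics [HS]. For the gas they were high or low density with a drift [HHSST], [BHSSTa], [BHSSTb].

To our knowledge, the best non-perturbative results are the following. Hilário, Kious and Teixeira [HKT] treat both environments for $d=1$ and a nearest-neighbor walker which responds monotonically to its own site. They obtain a velocity at all but at most two densities. Conchon-Kerjan, Kious and Rodriguez [CKR] show that these two densities coincide, which leaves the critical density open. Bethuelsen and Völlering [BV] treat the gas at every density when $d\ge5$.

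Theorems 1 and 2 cover the critical density and all uniformly elliptic finite range rules on the line. Theorem 1 also covers the gas in dimensions 2, 3 and 4.

Our starting point is the half-space method by which Kesten and Sidoravicius [KS] proved a shape theorem for an infection carried by the same gas. An object which moves at positive speed in a direction $u$ outruns the diffusing particles that it has met. When it is restarted in a half-space ahead of its furthest position, it therefore sees a nearly independent copy of the system. In [KS] this yields a speed $\lambda(u)$ for each direction. Their Lemma 7 then shows that any speed attained as a lim sup with positive probability is at most $\lambda(u)$.

Sections 3 and 4 carry out this plan for the walker. The monotonicity and superconvolutivity used in [KS] are not available, and we replace them by a count of record times. This count is related to Zerner's argument [Z] for static i.i.d. environments. Space-time cones were used for the present model in [HHSST], and forced steps were used to gain independence in [CZ].

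It then remains to show that the limit is not random. For $d=1$ we adapt the crossing argument of Zerner and Merkl [ZM]. For $d\ge2$, paths need not cross in space-time. The analogous zero-one problem for static environments in $d\ge3$ was long open; a solution is announced in [O], and we do not use it. In Section 5 we show instead that the gas erases the trail of a ballistic walker so well that the walker can start afresh in any direction.

**Remark 2.** We do not prove that the limit is non-random for exclusion in $d\ge2$, since Section 5 uses the independence of the particles. Some of the papers cited above also give central limit theorems, or allow non-elliptic rules, in their regimes. We do not address these questions.

We write $|x|$ and $\langle x,u\rangle$ for the Euclidean norm and inner product, and $|B|$ for the cardinality of $B$. The law of the walker started at $x$ at time $n$ is $P^\eta_{x,n}$. The letters $K$ and $c$ denote finite positive constants which may change from line to line. They may depend on the model and on the parameters $u,\delta$ introduced in Section 3.

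## 2. The construction and two known results

Let the step of the walker at time $n$ be a function of $\eta_n(X_n+\cdot)|_B$ and of a uniform variable $U_n$. The $U_n$ are independent of each other and of the environment.

We represent the gas by a Poisson process $\omega$ of trajectories $w:\{0,1,\dots\}\to\mathbb Z^d$. Its intensity $\Lambda$ is $\rho$ times the sum over $x$ of the laws of $x+S$.

We represent exclusion by stirring. Each site initially holds a label with a Bernoulli($\rho$) color, and neighboring labels are exchanged at the rings of independent Poisson clocks. In case (E), "particle" will mean a label of either color. A single label moves as a continuous time simple random walk, which we again call $S$.

A particle is *discovered at time $k$* if its trajectory lies in

$$W_k=\{w: w(k)\in X_k+B,\ \ w(j)\notin X_j+B\text{ for all }j<k\}.$$

In case (G), let $\mathcal F_n$ be generated by $X_0,\dots,X_n$ and the trajectories, up to time $n$, of the particles discovered before time $n$. Define $\mathcal F_n^*$ in the same way, but with the entire trajectories of these particles.

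To compute conditional laws, fix a non-random path of length $n$ and form $W_0,\dots,W_{n-1}$ from it. The restrictions of $\omega$ to these disjoint sets, and to the complement of their union, are independent. Whether the walker follows the path depends only on $U_0,\dots,U_{n-1}$ and on the positions, before time $n$, of the particles in these sets. This gives:

**(2.1)** *Given $\mathcal F_n$ or $\mathcal F_n^*$, the particles not discovered before time $n$ form a Poisson process with intensity $\Lambda$ restricted to $(W_0\cup\dots\cup W_{n-1})^c$. Given $\mathcal F_n$, the discovered particles continue as independent copies of $S$, independently of that Poisson process.*

In particular, given $\mathcal F^*_k$, the number $\nu_k=\omega(W_k)$ is Poisson with mean $\Lambda(W_k)\le\rho|B|$. After time $k$ these $\nu_k$ particles move as independent copies of $S$.

In case (E), let $\mathcal F_n$ be generated by $X_0,\dots,X_n$, the stirring up to time $n$, and the colors of the particles discovered before time $n$. The same reasoning gives:

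**(2.2)** *Given $\mathcal F_n$, the remaining colors are i.i.d. Bernoulli($\rho$). The stirring after time $n$ is independent of all colors and of $\mathcal F_n$.*

Write $p_s(x)=P\{S_s=x\}$.

**Lemma A.** *For $s\ge1$, $r\ge0$ and $x\in\mathbb Z^d$,*

$$P\{\max_{j\le s}|S_j|\ge r\}\le Ke^{-c\min(r^2/s,\,r)},\qquad p_s(x)\le Ks^{-d/2}e^{-c|x|/\sqrt s}.$$

The first bound is Bernstein's maximal inequality. The second follows by splitting the walk at half time and using the first bound together with $\sup_xp_s(x)\le Ks^{-d/2}$ (see [Sp], Section 7).

For a function $F$ of a configuration $\zeta$, let $\nabla_xF(\zeta)$ be the change in $F$ when one particle is added at $x$. Let $E_b$ denote expectation when the $\zeta(x)$ are independent Poisson variables with means $b(x)$. The Fock space isometry ([LP], Theorem 1.1) contains the following inequality.

**Lemma B.** *For bounded measurable $F$ and $j\ge1$,*

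$$\sum_{x_1,\dots,x_j}b(x_1)\cdots b(x_j)\,\big(E_b\nabla_{x_1}\cdots\nabla_{x_j}F\big)^2\le j!\,E_bF^2 .$$

## 3. Restarting in a half-space

This section and the next apply to both environments. Fix a unit vector $u$ and $\delta>0$. We call $n$ a *record* if

$$\langle X_n-X_k,u\rangle\ge\delta(n-k)\quad\text{for all }k\le n, \tag{3.1}$$

and we denote this event by $\mathcal R_n$. After a record we shall look at the environment in the moving half-space

$$\mathcal H(T,L)=\{(x,s):s\ge T,\ \langle x,u\rangle\ge\delta s-L\}.$$

The past can be felt there if some discovered particle has moved unusually fast. To measure this, choose $\beta>0$ so small that $\theta:=E\exp(\beta[\langle S_1,u\rangle-\delta])<1$, and put

$$Z_n=\sum_{k<n}\ \sum_{w\text{ discovered at time }k}\exp\big(\beta[\langle w(n)-w(k),u\rangle-\delta(n-k)]\big).$$

**Lemma 1.** *Almost surely, for every $J>0$, the set $\{n:Z_n>J\}$ has upper density at most $KJ^{-1/2}$.*

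*Proof.* $Z_n$ is $\mathcal F_n$-measurable and $Z_0=0$. By (2.1) or (2.2), $\mathbb E[Z_{n+1}\mid\mathcal F_n]\le\theta(Z_n+K)$. Hence $\sup_n\mathbb EZ_n<\infty$, and

$$\mathbb E[\sqrt{Z_{n+1}}\mid\mathcal F_n]\le\sqrt\theta\sqrt{Z_n}+K .$$

The martingale differences $\sqrt{Z_{n+1}}-\mathbb E[\sqrt{Z_{n+1}}\mid\mathcal F_n]$ are bounded in $L^2$, so their averages tend to 0 a.s. Summing over $n$ gives $(1-\sqrt\theta)\sum_{n\le N}\sqrt{Z_n}\le KN+o(N)$, which implies the lemma. ∎

**Proposition 2.** *Let $T,L\ge0$. On $\mathcal R_n$, the conditional law given $\mathcal F_n$ of*

$$\{\eta_{n+s}(X_n+x):(x,s)\in\mathcal H(T,L)\}$$

*is within $Ke^{\beta L}(1+Z_n)\theta^T$, in total variation, of the law of $\eta$ restricted to $\mathcal H(T,L)$.*

*Proof.* In case (G), remove the particles discovered before time $n$. Replace them by a new Poisson sample with intensity $\Lambda$ restricted to $W_0\cup\dots\cup W_{n-1}$. In case (E), give the discovered particles new independent colors. By (2.1) or (2.2), the resulting environment, seen from $(X_n,n)$, has the law of $\eta$ given $\mathcal F_n$. It differs from the true environment only along the trajectories which were removed, added or recolored.

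Suppose that such a trajectory $w\in W_k$ satisfies $(w(n+s)-X_n,s)\in\mathcal H(T,L)$. By (3.1),

$$\langle w(n+s)-w(k),u\rangle-\delta(n+s-k)\ge-L-R .$$

Multiply the left side by $\beta$, exponentiate, and sum over trajectories. The conditional mean of this sum is $\theta^sZ_n$ for the discovered particles. For the added ones it is $\sum_{k<n}\Lambda(W_k)\theta^{n+s-k}\le K\theta^s$. Markov's inequality and a sum over $s\ge T$ complete the proof. ∎

## 4. From half-spaces to a limiting velocity

Let $\underline V(u)$ and $\overline V(u)$ be the lim inf and lim sup of $\langle X_n,u\rangle/n$. We first show that a speed which is exceeded along a subsequence can be maintained forever with positive probability. The reason is that a fast stretch of path contains a positive density of records followed by long fast runs. By Proposition 2, such runs cannot be much more likely after a record than at time 0.

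To make this precise, put $x_n=\langle X_n,u\rangle-\delta n$ and

$$a_n=x_{n+1}-x_n,\qquad b_n=\max_{k\le n+1}x_k-\max_{k\le n}x_k .$$

Then $|a_n|\le R+\delta$ and $0\le b_n\le R$. If $b_n>0$, then $n+1$ is a record.

By a *limit law* we mean a weak subsequential limit $Q$, as $N\to\infty$, of the empirical distribution of the $N$ shifted sequences $(a_{n+k},b_{n+k})_{k\ge0}$, $0\le n<N$. The sequence space is compact and each limit law is shift invariant. By Birkhoff's theorem, the Cesàro limits $\bar a,\bar b$ of the two coordinates exist $Q$-a.s.

If $m<n$ and $b_m,b_n>0$, then $\sum_{k=m+1}^na_k=\sum_{k=m+1}^nb_k$. The sequences with this property form a closed set, so the property holds $Q$-a.s. Consequently

$$\bar a=\bar b\quad Q\text{-a.s. on }\{\bar b>0\}. \tag{4.1}$$

**Lemma 3.** *Let $0<\delta\le\mu$ and suppose that $\mathbb P\{\underline V(u)\ge\mu\}=0$. Then almost surely every limit law satisfies $Q\{\bar b>\mu-\delta\}=0$. In particular, $\overline V(u)\le\mu$ almost surely.*

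*Proof.* **Step 1.** For integers $L,M\ge1$ let

$$G_n(L,M)=\mathcal R_n\cap\{\langle X_{n+s}-X_n,u\rangle\ge\mu s-L\text{ for }0\le s\le M\}.$$

We claim that a.s., for every $L$, the upper density of $\{n:G_n(L,M)\text{ occurs}\}$ tends to 0 as $M\to\infty$.

For $T<M$ define

$$F(\eta)=\max_{|y|\le RT}P^\eta_{y,T}\{\langle X_s,u\rangle\ge\mu s-L\text{ for }T\le s\le M\}.$$

This function has values in $[0,1]$. Since $\mu\ge\delta$, it depends only on $\eta$ in $\mathcal H(T,L+R)$. By stationarity,

$$\mathbb EF\le(2RT+1)^d\,\mathbb P\{\langle X_s,u\rangle\ge\mu s-L-RT\text{ for }0\le s\le M-T\}.$$

By hypothesis the right side tends to 0 as $M\to\infty$.

On $\{Z_n\le J\}$, Proposition 2 gives

$$\mathbb P\{G_n\mid\mathcal F_n\}\le Ke^{\beta L}(1+J)\theta^T+\mathbb EF .$$

Since $G_n\in\mathcal F_{n+M}$, the variables $1_{G_n}-\mathbb P\{G_n\mid\mathcal F_n\}$ are bounded martingale differences along each residue class modulo $M$. Their averages therefore tend to 0. By Lemma 1, the upper density in the claim is at most

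$$KJ^{-1/2}+Ke^{\beta L}(1+J)\theta^T+\mathbb EF .$$

Let $M$, then $T$, then $J$ tend to infinity. This proves the claim.

**Step 2.** Fix a sample point at which the claim holds, and suppose that $Q\{\bar b>\mu-\delta\}>0$ for some limit law. This event is shift invariant, so the integral of $b_0$ over it equals that of $\bar b$ and is positive. Hence, by (4.1), $Q\{b_0>0,\ \bar a>\mu-\delta\}>0$. For some integer $L$ the event

$$\{b_0>0,\ \ a_1+\dots+a_s>(\mu-\delta)s-L\text{ for all }s\ge1\}$$

then has $Q$-probability $\kappa>0$.

If we keep only the conditions with $s\le M$, we obtain an open set. When the $n$-th shifted sequence lies in this set, $G_{n+1}(L,M)$ occurs. By the portmanteau theorem, the upper density in Step 1 is at least $\kappa$ for every $M$. This is a contradiction.

For the last assertion take $\delta=\mu$. Then $\int b_0\,dQ=0$ for every limit law, so that $\max_{k\le N}x_k=o(N)$. ∎

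Next we show that a walker with positive upper speed has infinitely many chances to adopt any speed which can be maintained.

**Lemma 4.** *Let $\mu>0$ and suppose that $\mathbb P\{\underline V(u)>\mu\}>0$. Then $\underline V(u)\ge\mu$ almost surely on $\{\overline V(u)>0\}$.*

*Proof.* Choose $L$ such that

$$\kappa:=\mathbb P\{\langle X_s,u\rangle\ge\mu s-L\text{ for all }s\}>0 .$$

Take a rational $0<\delta\le\min(\mu,d^{-1/2})$ and a unit vector $e\in\mathbb Z^d$ with $\langle e,u\rangle\ge d^{-1/2}$. The function

$$P^\eta_{Te,T}\{\langle X_s-Te,u\rangle\ge\mu(s-T)-L\text{ for all }s\ge T\}$$

has mean $\kappa$ and depends only on $\eta$ in $\mathcal H(T,L+R)$.

Given an integer $J$, choose $T$ so large that the corresponding error in Proposition 2 is at most $\kappa/2$ on $\{Z_n\le J\}$. In any environment the walker makes $T$ consecutive steps $e$ with probability at least $\varepsilon^T$. Therefore

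$$\mathbb P\{\underline V(u)\ge\mu\mid\mathcal F_n\}\ge\varepsilon^T\kappa/2\quad\text{on }\mathcal R_n\cap\{Z_n\le J\}.$$

By Lévy's zero-one law, $\underline V(u)\ge\mu$ a.s. on the event that $\mathcal R_n\cap\{Z_n\le J\}$ occurs infinitely often.

On $\{\overline V(u)>\delta\}$ the records have positive upper density, because $b_n\le R$. By Lemma 1, the event just described then occurs for some $J$. Since $\delta$ can be arbitrarily small, the lemma follows. ∎

**Corollary 5.** *For each unit vector $u$ there is a constant $\lambda(u)\ge0$ such that $\langle X_n,u\rangle/n\to\lambda(u)$ a.s. on $\{\overline V(u)>0\}$. The limit $V=\lim X_n/n$ exists a.s. and takes at most three values. Any two distinct non-zero values point in opposite directions.*

*Proof.* Let $\lambda(u)$ be the essential supremum of $\max(\overline V(u),0)$. If $0<\mu<\mu'<\lambda(u)$, then Lemma 3 shows that $\mathbb P\{\underline V(u)\ge\mu'\}>0$. Lemma 4 then gives $\underline V(u)\ge\mu$ a.s. on $\{\overline V(u)>0\}$. This proves the first statement.

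Applying it to $u$ and $-u$, we see that $\langle X_n,u\rangle/n$ converges a.s. to one of $\lambda(u)$, $0$, $-\lambda(-u)$. Taking coordinate vectors for $u$ shows that $V$ exists and has finitely many values.

Let $v,v'$ be non-zero values, each of positive probability, which do not point in opposite directions. The unit vectors $u$ with $\langle v,u\rangle>0$ and $\langle v',u\rangle>0$ span $\mathbb R^d$. For each of them $\langle v,u\rangle=\lambda(u)=\langle v',u\rangle$. Thus $v=v'$. ∎

In Section 5 we shall need to know that long gaps between records take up little time. Let

$$\tau(k)=\inf\{j\ge0:k+j\text{ is a record}\}.$$

**Lemma 6.** *Let $0<\delta<\lambda(u)$. Almost surely on $\{\langle V,u\rangle>0\}$, the upper density of $\{k:\tau(k)>j\}$ tends to 0 as $j\to\infty$.*

*Proof.* On this event every limit law has $\int\bar b\,dQ=\int b_0\,dQ=\lambda(u)-\delta$. Lemma 3, applied to all rational $\mu>\lambda(u)$, gives $\bar b\le\lambda(u)-\delta$. Hence $\bar b=\lambda(u)-\delta>0$, $Q$-a.s.

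If $\tau(k)>j$, then $b_k=\dots=b_{k+j-1}=0$, and this is a closed condition. If the upper densities stayed above some $\kappa>0$, a diagonal subsequence would give a limit law with $Q\{b_0=\dots=b_{j-1}=0\}\ge\kappa$ for all $j$. This contradicts $\bar b>0$. ∎

**Proof of Theorem 2, and of Theorem 1 for $d=1$.** By Corollary 5 we need only show that, for $d=1$, two values $v_1<v_2$ of $V$ cannot both have positive probability. Suppose that they do, and put

$$\phi(x,n)=P^\eta_{x,n}\{X_s/s\to v_2\}.$$

Then $\phi(X_n,n)\to1_{\{V=v_2\}}$ a.s.

The subgroup $\Gamma\subset\mathbb Z$ generated by $\mathcal E-\mathcal E$ contains 2. There is an $m$ with the following property: any two sites whose difference lies in $\Gamma\cap[-2R,2R]$ can be led to a common site by two paths of $m$ steps from $\mathcal E$. Put $\kappa=\varepsilon^m/3$.

For large $n_0$, each of the following holds for a set of environments of positive probability:

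$$P^\eta_{0,0}\{V=v_1,\ \phi(X_n,n)\le\kappa\text{ for all }n\ge n_0\}>0,$$

$$P^\eta_{0,0}\{V=v_2,\ \phi(X_n,n)\ge1-\kappa\text{ for all }n\ge n_0\}>0 .$$

The environment is a factor of an i.i.d. family indexed by $\mathbb Z$, so it is ergodic under translation by 2. Hence, in almost every environment, there is a path $\gamma_1$ of the first kind and a path $\gamma_2$ of the second kind, both starting from even sites, with $\gamma_1(0)>\gamma_2(0)+2Rn_0$.

Since $v_1<v_2$, there is an $n\ge n_0$ with $\gamma_1(n)-\gamma_2(n)\in\Gamma\cap[-2R,2R]$. Let $z$ be a site which can be reached from both positions in $m$ steps. By (1.1),

$$\varepsilon^m\phi(z,n+m)\le\kappa,\qquad\varepsilon^m\big(1-\phi(z,n+m)\big)\le\kappa .$$

Adding these inequalities contradicts the choice of $\kappa$. ∎

## 5. Proof of the law of large numbers for $d\ge2$

From now on we consider the gas with $d\ge2$. Assume that $V$ is not a.s. constant. Then there is a $v\ne0$ with $0<\mathbb P\{V=v\}<1$. We define records with

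$$u=v/|v|,\qquad\delta=|v|/2 .$$

By Corollary 5, $\lambda(u)=|v|$, and $\langle V,u\rangle\le0$ on $\{V\ne v\}$. Thus

$$\text{a.s. on }\{V\ne v\}\text{ there are only finitely many records.} \tag{5.1}$$

Let $\Psi(\zeta)$ be the probability that $X_n/n$ does not converge to $v$ when the gas starts from the configuration $\zeta$. This is well defined for configurations of polynomial growth, which are the only ones that occur below. Put $\bar\Psi=E_\rho\Psi=\mathbb P\{V\ne v\}>0$.

We shall show that, shortly after a typical record, the mean of $\Psi$ is again close to $\bar\Psi$. Proposition 2 is not enough for this, because the walker may now return to its trail.

Here is the idea. The particles discovered about $N$ time units ago leave a density fluctuation with squared $\ell^2$-norm of order $N^{1-d/2}$. For $d\ge3$ this is summable over dyadic $N$. For $d=2$ it is not, and we must also use that the walker inspects only boundedly many sites per step.

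Two lemmas prepare the argument. The first says that well spread particles, added to a Poisson background, are nearly Poisson themselves.

**Lemma 7.** *Let $b\ge\rho/2$ be a bounded function on $\mathbb Z^d$. Let $\zeta$ be a Poisson configuration with intensity $b$, plus finitely many independent particles with distributions $q_i$. Then*

$$\big|E\Psi(\zeta)-E_{b+\sum q_i}\Psi\big|\le K\Big(\sum_{i,j}\langle q_i,q_j\rangle^2\Big)^{1/2}+K\sum_i\|q_i\|_2^3,$$

*where the inner product and norm are those of $\ell^2(\mathbb Z^d)$.*

*Proof.* The operators $D_i=\sum_xq_i(x)\nabla_x$ are bounded in the supremum norm and commute. For $0\le s\le1$, both $1+sD_i$ and $e^{sD_i}$ are Markov operators. The first adds, with probability $s$, a particle with distribution $q_i$. The second adds a Poisson configuration with intensity $sq_i$.

Put

$$G_s=\prod_i(1+sD_i)e^{(1-s)D_i},$$

and let $G_{s,i}$ be this product with the factor $1+sD_i$ omitted. We must bound $E_bG_1\Psi-E_bG_0\Psi$. Since $G_{s,i}=G_s-sD_iG_{s,i}$,

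$$\frac{d}{ds}G_s=-s\sum_iD_i^2G_{s,i}=-s\sum_iD_i^2G_s+s^2\sum_iD_i^3G_{s,i}.$$

The functions $G_s\Psi$ and $G_{s,i}\Psi$ have values in $[0,1]$. Lemma B and the Cauchy–Schwarz inequality therefore give

$$\Big|E_b\sum_iD_i^2G_s\Psi\Big|\le K\Big\|\sum_iq_i\otimes q_i\Big\|_2,\qquad|E_bD_i^3G_{s,i}\Psi|\le K\|q_i\|_2^3 .$$

Finally, $\|\sum_iq_i\otimes q_i\|_2^2=\sum_{i,j}\langle q_i,q_j\rangle^2$. Integrate over $s$. ∎

The second lemma limits the ability of the walker to detect a change $m$ in the initial intensity. Before time $M$ it meets only $O(M)$ particles, and by time $M$ the change has been smoothed to $p_M*m$.

**Lemma 8.** *There are non-random functions $h_M\ge0$ on $\mathbb Z^d$, with $\sum_yh_M(y)\le KM$, for which the following holds. If $m=\sum_jm_j$ is a finite sum of summable functions, $m\ge-\rho/2$, and the $M_j$ are positive integers, then*

$$|E_{\rho+m}\Psi-\bar\Psi|\le K\sum_j\Big[\|p_{M_j}*m_j\|_2+\Big(\sum_yh_{M_j}(y)\,m_j(y)^2\Big)^{1/2}\Big].$$

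*Proof.* **Step 1.** With initial intensity $\rho+m$, the trajectories have intensity $(1+f)\Lambda$, where $f(w)=m(w(0))/\rho\ge-1/2$. Split $W_k$ into the sets

$$W_{k,z}=W_k\cap\{w(k)=X_k+z\},\qquad z\in B.$$

The walker can be generated by revealing, at stage $k$, the numbers $\omega(W_{k,z})$, then the trajectories of these particles *from time $k$ on*, and then $U_k$. Given the earlier stages, the numbers are independent Poisson variables. Their means are $\Lambda(W_{k,z})$ in the stationary gas and $\int_{W_{k,z}}(1+f)\,d\Lambda$ in the perturbed gas. Everything else that is revealed has the same conditional law in both.

The relative entropy of Poisson($a$) with respect to Poisson($a(1+x)$) is $a(x-\log(1+x))$. This is at most $ax^2$ for $x\ge-1/2$. The chain rule and Pinsker's inequality now give

$$|E_{\rho+m}\Psi-\bar\Psi|^2\le\mathbb E\sum_{k,z}\frac{\big(\int_{W_{k,z}}f\,d\Lambda\big)^2}{\Lambda(W_{k,z})}=\mathbb E\|\Pi f\|^2 .$$

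Here null sets are omitted from the sum, the norm is that of $L^2(\Lambda)$, and $\Pi$ is the orthogonal projection onto the closed span of the indicators of the $W_{k,z}$. The expectation refers to the stationary gas. By the triangle inequality it suffices to bound $(\mathbb E\|\Pi f\|^2)^{1/2}$ for a single summable function $m$ and a single $M$.

**Step 2.** Fix the path of the walker. Let $O=W_0\cup\dots\cup W_{M-1}$, so that $\Lambda(O)\le\rho|B|M$. Call a site $y$ *depleted* if $\Lambda(O\cap\{w(M)=y\})>\rho/2$. There are at most $2|B|M$ depleted sites. Hence

$$O'=O\cup\{w(M)\text{ is depleted}\}$$

satisfies $\Lambda(O')\le3\rho|B|M$.

Let $\psi$ be in the range of $\Pi$, with $\|\psi\|=1$. Off $O$, it agrees with a function of $(w(s))_{s\ge M}$, determined by the first time $k\ge M$ with $w(k)\in X_k+B$ and the position at that time. Let $\psi'$ be this function multiplied by the indicator that $w(M)$ is not depleted. Then $\psi'=\psi$ off $O'$.

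The Markov property at time $M$, together with the definition of a depleted site, gives $\|\psi'\|^2\le2\|\psi'1_{O^c}\|^2\le2$. The Markov property also gives

$$\Big|\int f\psi'\,d\Lambda\Big|\le\rho^{-1/2}\|p_M*m\|_2\,\|\psi'\| .$$

Now write $\int f\psi=\int f\psi'+\int_{O'}f(\psi-\psi')$ and take the supremum over $\psi$. We obtain

$$\|\Pi f\|\le K\|p_M*m\|_2+3\|f1_{O'}\| .$$

Put $h_M(y)=\mathbb E\,\Lambda(O'\cap\{w(0)=y\})$. Then $\sum_yh_M(y)\le KM$ and $\mathbb E\|f1_{O'}\|^2=\rho^{-2}\sum_yh_M(y)m(y)^2$. ∎

For a sequence $y_n\ge0$, write $\operatorname{Av}y_n=\limsup_{n_*\to\infty}n_*^{-1}\sum_{n<n_*}y_n$.

**Proposition 9.** *As $T\to\infty$ through powers of 2,*

$$\operatorname{Av}\,\Big|\mathbb E\big[\Psi\big(\eta_{n+T}(X_n+\cdot)\big)-\bar\Psi\,;\ \mathcal R_n\big]\Big|\to0 .$$

*Proof.* Put $t=n+T$, and let $A_k=t-k$ be the *age* of a time $0\le k<n$. Fix a negative power of two $\sigma\le\delta/(12R)$, and take $T\ge1/\sigma$. For $N=T,2T,4T,\dots$ define

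$$I_N=\{0\le k<n:N\le A_k<2N\},\qquad\ell=\sigma N,\qquad r_N=\ell\,(\lfloor t/\ell\rfloor-2).$$

The sets $I_N$ partition $\{0,\dots,n-1\}$. We have $2\ell\le t-r_N<3\ell$, and $k\le r_N$ for $k\in I_N$. A particle discovered at a time in $I_N$ is said to be *released* at time $r_N$. The constants below do not depend on $n$, $T$ or $N$.

**Step 1.** We first arrange that released particles move independently of the walker. Define $\widetilde X_0,\dots,\widetilde X_n$ from the same $\omega$ and $U_k$ as $X$, with one change: at times after its release, a particle discovered by $\widetilde X$ is ignored. A tilde will indicate that an object is formed from $\widetilde X$.

Let $\mathcal B_n$ be the event that some particle discovered at some time $k<n$ has

$$\max_{k\le j\le t}|w(j)-X_k|>A_k^{2/3}.$$

The description of newly discovered particles after (2.1) applies to both walkers. By Lemma A,

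$$\mathbb P(\mathcal B_n)+\mathbb P(\widetilde{\mathcal B}_n)\le K\sum_{A>T}e^{-cA^{1/3}}=:\epsilon_T,$$

and $\epsilon_T\to0$.

Suppose that $\mathcal R_n\setminus\mathcal B_n$ occurs. Let $k\in I_N$ and $r_N<j<n$. Then $T$ and $n-j$ are both less than $3\sigma N$, so $n-k\ge N/2$. By (3.1),

$$\langle X_j-X_k,u\rangle\ge\delta N/2-3\sigma RN\ge\delta N/4 .$$

A particle discovered at time $k$ stays within $(2N)^{2/3}$ of $X_k$. For large $T$, therefore, no particle is seen at a time $j<n$ after its release. Induction on $j$ shows that $X$ and $\widetilde X$ agree up to time $n$. The same argument applies on $\widetilde{\mathcal R}_n\setminus\widetilde{\mathcal B}_n$. Thus

$$\mathcal R_n\setminus\mathcal B_n=\widetilde{\mathcal R}_n\setminus\widetilde{\mathcal B}_n,\quad\text{and the two paths agree on this event.} \tag{5.2}$$

**Step 2.** We next reduce the proposition to two estimates. For each particle $w_i$ discovered at a time in $I_N$, let

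$$y_i=w_i(r_N),\qquad q_i=p_{t-r_N}(\cdot-y_i).$$

Further, define

$$g(x)=\sum_{k<n}\Lambda(W_k\cap\{w(t)=x\}),$$

$$\varphi_{k,r}(x)=(\omega-\Lambda)(W_k\cap\{w(r)=x\})\quad(k\le r).$$

By the Markov property of $S$,

$$\sum_iq_i-g=\sum_Nm_N,\qquad\text{where }m_N=\sum_{k\in I_N}p_{t-r_N}*\varphi_{k,r_N}.$$

With $M=M(N)=\lceil N^{5/4}\rceil$, put

$$\Xi'_n=\|g\|_\infty+\Big(\sum_{i,j}\langle q_i,q_j\rangle^2\Big)^{1/2}+\sum_i\|q_i\|_2^3,$$

$$\Xi''_n=\sum_N\Big[\|p_M*m_N\|_2+\Big(\sum_yh_M(y)\,m_N(X_n+y)^2\Big)^{1/2}\Big].$$

Let $\mathcal G$ be generated by the path $\widetilde X$ and the trajectories, up to their release times, of the particles which it discovers before time $n$. Whether $\widetilde X$ follows a given path does not depend on the motion of these particles after release.

The argument for (2.1) therefore identifies the law of $\eta_t$ given $\mathcal G$. It is that of a Poisson configuration with intensity $\rho-\widetilde g$, plus independent particles with distributions $\widetilde q_i$. Lemmas 7 and 8 yield

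$$\big|\mathbb E[\Psi(\eta_t(\widetilde X_n+\cdot))\mid\mathcal G]-\bar\Psi\big|\le K\min(1,\widetilde\Xi'_n+\widetilde\Xi''_n).$$

If $\|\widetilde g\|_\infty>\rho/2$ the lemmas do not apply, but the inequality is then trivial.

Since $\widetilde{\mathcal R}_n\in\mathcal G$, we may integrate over this event and use (5.2) to remove the tildes. The absolute value in the proposition is thus at most

$$K\epsilon_T+K\,\mathbb E[\min(1,\Xi'_n);\mathcal R_n\setminus\mathcal B_n]+K\,\mathbb E[\Xi''_n;\mathcal R_n]. \tag{5.3}$$

From here on only the original walker appears.

**Step 3.** We estimate $\Xi'_n$. This quantity can be large if the walker lingered somewhere for a time comparable to the age of that visit. Lemma 6 will show that this is rare. Define

$$\nu_k^*=\max_{0\le j\le k}\frac{\nu_{k-j}+\dots+\nu_k}{j+1},\qquad\Delta_n=\sum_{k<n}(1+\nu_k^*)^2\,\frac{\tau(k)+A_k^{2/3}}{A_k^2}.$$

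We claim that

$$\min(1,\Xi'_n)\le K\sqrt{\Delta_n}\quad\text{on }\mathcal R_n\setminus\mathcal B_n. \tag{5.4}$$

Let $k\le k'<n$. Applying (3.1) at the record $k'+\tau(k')$ gives

$$\langle X_{k'}-X_k,u\rangle\ge\delta(k'-k)-R\tau(k').$$

Call the pair *close* if $k'-k\le C(\tau(k')+A_{k'}^{2/3})$. Since $A_k^{2/3}\le A_{k'}^{2/3}+(k'-k)^{2/3}$, we can fix $C$ so large that

$$|X_{k'}-X_k|\ge3A_k^{2/3}\quad\text{whenever the pair is not close.}$$

Suppose that particles $i$ and $j$ are discovered at times $k$ and $k'$. By Lemma A and $d\ge2$,

$$\langle q_i,q_j\rangle\le KA_k^{-1}\exp\big(-c|y_i-y_j|/\sqrt{A_k}\big).$$

For a close pair the square of this is at most $KA_{k'}^{-2}$. For any other pair we have $|y_i-y_j|\ge A_k^{2/3}$ off $\mathcal B_n$, so the square is at most $KA_k^{-4}$.

For fixed $k'$, at most $K\nu_{k'}^*(\tau(k')+A_{k'}^{2/3})$ particles are discovered at times $k$ which form a close pair with $k'$. Also, summation by parts gives $\sum_{k\le k'}\nu_kA_k^{-4}\le K\nu_{k'}^*A_{k'}^{-3}$. As $\nu_{k'}\le\nu_{k'}^*$, it follows that

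$$\sum_{i,j}\langle q_i,q_j\rangle^2\le K\Delta_n .$$

Similarly, $g(x)\le K\sum_kA_k^{-1}\exp(-c|x-X_k|/\sqrt{A_k})$. Squaring, and splitting into close pairs and the others, gives

$$g(x)^2\le K\sum_{k\le k'}\frac{\exp(-c|X_k-X_{k'}|/\sqrt{A_k})}{A_kA_{k'}}\le K\Delta_n .$$

Finally, $\sum_i\|q_i\|_2^3\le K\sum_k\nu_kA_k^{-3/2}\le K\Delta_n$. This proves (5.4).

We average $\Delta_n$ by exchanging the sums, as one does for the Marcinkiewicz integral ([St], Chapter I). A record $n>k$ satisfies $n\ge k+\tau(k)$. Hence

$$\sum_{n<n_*}1_{\mathcal R_n}\Delta_n\le\sum_{k<n_*}(1+\nu_k^*)^2\big(\chi_k+KT^{-1/3}\big),$$

where

$$\chi_k=\frac{\tau(k)}{\tau(k)+T-1}\quad\text{if }\tau(k)<\infty,\qquad\chi_k=0\quad\text{otherwise.}$$

On $\{V=v\}$, Lemma 6 shows that $\operatorname{Av}\chi_k^2\to0$ as $T\to\infty$. On $\{V\ne v\}$ this average is zero by (5.1). Since $\chi_k\le1$, the reverse Fatou lemma and bounded convergence give $\operatorname{Av}\mathbb E\chi_k^2\to0$.

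The Hardy–Littlewood maximal inequality in $\ell^4$, together with $\mathbb E\nu_k^4\le K$, gives $\sum_{k<n_*}\mathbb E(1+\nu_k^*)^4\le Kn_*$. By Cauchy–Schwarz, $\operatorname{Av}\mathbb E[\Delta_n;\mathcal R_n]\to0$. In view of (5.4), the average of the second term of (5.3) tends to 0.

**Step 4.** We estimate $\Xi''_n$. For fixed $r$, $s$ and $z$, the variables $(p_s*\varphi_{k,r})(z)$, $0\le k\le r$, are martingale differences for the filtration $\mathcal F^*$. The variance formula for Poisson integrals gives

$$\mathbb E\big[\|p_s*\varphi_{k,r}\|_2^2\mid\mathcal F_k^*\big]=\Lambda(W_k)\|p_s\|_2^2\le K/s. \tag{5.5}$$

By orthogonality,

$$\mathbb E\|p_M*m_N\|_2^2\le KN/M\le KN^{-1/4}. \tag{5.6}$$

For the other term of $\Xi''_n$ we use that different records occur at different places. Fix $N$, and group the times $n$ into windows of $\ell$ consecutive integers on which $r_N$ has a constant value $r$. Within such a window, $I_N$ is always a subinterval of $[\max(r-2N,0),\,r]$. Let

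$$m^*(z)=\max_I\Big|\sum_{k\in I}(p_\ell*\varphi_{k,r})(z)\Big|,$$

where $I$ ranges over all such subintervals. This function is the same for all $n$ in the window. Doob's inequality and (5.5) give

$$\mathbb E\|m^*\|_2^2\le KN/\ell\le K .$$

Put $s(n)=t-r-\ell\in[\ell,2\ell)$. By Jensen's inequality, $m_N^2\le p_{s(n)}*(m^*)^2$.

At distinct records the values of $\langle X_n,u\rangle$ differ by at least $\delta$. By Lemma A, uniformly in $x$,

$$\sum_{n\text{ in the window}}1_{\mathcal R_n}\,p_{s(n)}(X_n+x)\le KN^{-1}\sum_{j\ge0}e^{-cj/\sqrt N}\le KN^{-1/2}.$$

Combining the last three estimates with $\sum_yh_M(y)\le KM$, we find

$$\mathbb E\sum_{n\text{ in the window}}1_{\mathcal R_n}\sum_yh_M(y)\,m_N(X_n+y)^2\le KMN^{-1/2}.$$

Let $n_*\ge T$. For $n<n_*$ the set $I_N$ is empty unless $N\le2n_*$. For such $N$, at most $Kn_*/N$ windows meet $[0,n_*)$. Thus

$$\frac1{n_*}\sum_{n<n_*}\mathbb E\Big[\sum_yh_M(y)\,m_N(X_n+y)^2;\ \mathcal R_n\Big]\le KMN^{-3/2}\le KN^{-1/4}. \tag{5.7}$$

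By (5.6), (5.7) and Cauchy–Schwarz,

$$\operatorname{Av}\mathbb E[\Xi''_n;\mathcal R_n]\le K\sum_{N=T,2T,\dots}N^{-1/8}\le KT^{-1/8}.$$

The averages of all three terms of (5.3) therefore tend to 0. ∎

**Proof of Theorem 1 for $d\ge2$.** For even $T$, the walker can return to $X_n$ at time $n+T$ by stepping back and forth along one edge. In any environment this has probability at least $\varepsilon^T$. The Markov property of the gas at time $n+T$ gives

$$\mathbb E\big[\Psi(\eta_{n+T}(X_n+\cdot));\ \mathcal R_n\big]\le\varepsilon^{-T}\,\mathbb P\{\mathcal R_n,\ V\ne v\}.$$

For fixed $T$ the right side tends to 0 as $n\to\infty$, by (5.1). Proposition 9 then implies that

$$\bar\Psi\cdot\operatorname{Av}\mathbb P(\mathcal R_n)=0 .$$

On $\{V=v\}$, however, $\max_{k\le n}x_k\sim\delta n$. This maximum increases only at records, and by at most $R$ each time. The records therefore have lower density at least $\delta/R$, and Fatou's lemma gives

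$$\operatorname{Av}\mathbb P(\mathcal R_n)\ge\frac\delta R\,\mathbb P\{V=v\}>0 .$$

Since $\bar\Psi>0$, this is a contradiction. Hence $V$ is almost surely constant. ∎
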